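# A better-than-2 approximation for the minimum-cost 2-edge-connected spanning subgraph problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $(2-10^{-10})$-approximation algorithm for the minimum-cost 2-edge-connected spanning subgraph problem with arbitrary nonnegative costs. This improves the factor 2 of Khuller and Vishkin (1994). The algorithm augments a spanning tree greedily and earns a reward for each tree edge that becomes redundant. A top-down coloring of the links turns these rewards into savings. The main structural lemma shows that an optimal solution splits into thin pieces which, each on its own, earn a constant fraction of the rewards in total.

## 1. Introduction

In **weighted 2-ECSS** we are given a 2-edge-connected multigraph $G=(V,E)$ with costs $c\in\mathbb Q_{\ge0}^E$. We seek a cheapest $H\subseteq E$ such that $(V,H)$ is 2-edge-connected. Each edge may be used at most once. We write $\mathrm{OPT}$ for the optimal cost and $m=|E|$.

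**Previous results.** The best known ratio for general costs is 2, due to Khuller and Vishkin [15]. It also follows from Jain's iterated rounding [14]. Improving it is a long-standing open problem; see, for example, [6]. Ratios below 2 were known in special cases:

- Unit costs admit ratio $5/4$ [4], and slightly less [12].
- If the zero-cost edges contain a spanning tree, the problem is weighted tree augmentation. Traub and Zenklusen obtained $1.5+\varepsilon$ [17], and Cohen-Addad, Drygala, Klein and Svensson obtained $1.49$ [6].
- For costs in $\{0,1\}$ (forest augmentation), Grandoni, Jabal Ameli and Traub first beat 2 [10].
- A December 2026 preprint [19] announces a ratio below 2 for bounded costs. Its text was not available to us, and we use nothing from it.

We remove all restrictions on the costs.

> **Theorem 1.** Weighted 2-ECSS has a deterministic polynomial-time $(2-10^{-10})$-approximation algorithm.

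In particular, the ratio holds for forest augmentation and matching augmentation with arbitrary link costs. We have optimized neither the ratio nor the very large exponent of the running time. The guarantee is relative to $\mathrm{OPT}$; we make no claim about the integrality gap of the cut LP.

**The idea.** Haddadan and Newman [11] construct 2-edge-connected subgraphs by choosing a suitable spanning tree and coloring the non-tree edges from the top down, extending a method of Iglesias and Ravi [13]. Their method gives an algorithmic proof of a theorem of DeVos, Johnson and Seymour [8]: a ninth of the weight of a 3-edge-connected graph can be deleted while keeping it 2-edge-connected.

We use this to recover part of the cost of the spanning tree itself. If $T$ is any spanning tree and $H$ is optimal, then no edge of $T\setminus H$ lies in a 2-edge-cut of $T\cup H$. So $H$ does more than augment $T$: it also earns a refund of $c(T\setminus H)/9$.

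The Khuller–Vishkin solution consists of a tree and an augmentation. The relative greedy method improves it if the augmentation costs noticeably more than $\mathrm{OPT}$, as exploited in [10]. That method stalls when both parts cost about $\mathrm{OPT}$, and this is exactly when the refund is large.

The difficulty is that several edges of $H$ must cooperate to make one tree edge redundant, whereas a greedy step can search only over *thin* edge sets. Section 3 resolves this for tree edges that are covered a bounded number of times, using the top-down order. Section 6 tailors the tree so that this case suffices. Sections 4 and 5 extend the decomposition theorem and dynamic program of Traub and Zenklusen [17], whose relative greedy method builds on [7, 18]. Section 7 proves Theorem 1.

We use two classical theorems without proof (see [16]).

- **Edmonds** [9]. If every nonempty vertex set avoiding $r$ in a digraph has at least two entering arcs, then there are two arc-disjoint spanning arborescences rooted at $r$. A cheapest such pair can be found in polynomial time.
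- **Tutte, Nash-Williams.** A 6-edge-connected multigraph has three edge-disjoint spanning trees. They can be found in polynomial time.

## 2. Preliminaries and top-down coloring

A *cut* is an edge set $\delta(X)$ with $\emptyset\ne X\subsetneq V$. Let $T$ be a rooted spanning tree. A *link* is a non-tree edge that is not a loop. We identify a link with the tree path between its ends, and say that it *covers* the edges of this path.

The *apex* of a link or subtree is its vertex nearest the root. A path is *vertical* if its apex is one of its ends. The *legs* of a link are the vertical paths from its apex to its two ends. The *trace* of a subtree on a path is the subpath formed by their common edges.

For a set $K$ of links and a tree edge $t$, let $K(t)$ be the set of links of $K$ that cover $t$.

- $K$ is **$w$-thin** if every vertex lies on at most $w$ links of $K$.
- A link *separates* two tree edges if it covers exactly one of them.
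- $K$ **certifies** $t$ if $|K(t)|\ge2$ and $K(t)\ne K(t')$ for every tree edge $t'\ne t$.

The cut whose only tree edge is $t$ meets $K$ in $K(t)$. The cut whose tree edges are $t$ and $t'$ meets $K$ in $K(t)\triangle K(t')$. Hence:

> **(C)** $K$ certifies $t$ if and only if every cut containing $t$ has at least three edges of $T\cup K$.

In particular, adding links preserves certification.

A *top-down order* is a linear order of the links by nondecreasing depth of apex. Its basic property, as in [11, 13], is the following.

> **(O)** Let $e$ lie above $f$ on a leg of $\ell$. If $g$ precedes $\ell$ and covers $f$, then $g$ covers $e$.

Indeed, both apexes lie above $f$, and the apex of $g$ is at least as high as that of $\ell$.

**Lemma 2 (refund).** Let $Q$ be a 2-edge-connected multigraph with costs $c\ge0$. Let $P$ be a set of edges, none of which lies in a cut of size two. In polynomial time we can find $D\subseteq P$ such that $c(D)\ge c(P)/9$ and $Q-D$ is 2-edge-connected.

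*Proof.* Suppose $Q$ has a cut $\{e,f\}$. Then $e,f\notin P$, and the hypothesis also holds for $Q/e$. Any $D$ that works for $Q/e$ works for $Q$. To see this, let $\delta$ be a cut with at most one edge outside $D$. If $e\notin\delta$, then $\delta$ is also such a cut of $Q/e$. If $e\in\delta$, then $\delta\triangle\{e,f\}$ is such a cut of $Q/e$. So we may assume that $Q$ is 3-edge-connected. Loops can be deleted freely.

We now follow [11]. Doubling every edge gives a 6-edge-connected graph. Hence $Q$ has three spanning trees such that each edge is absent from at least one of them.

Fix one of these trees and root it. Every tree edge is covered by at least two links. Process the links in top-down order and give each link two distinct colors out of three. A tree edge *misses* a color if no link covering it has that color so far. For each leg of the current link, include a color missed by the highest edge of that leg that misses a color, if there is such an edge. By (O), all lower edges of the leg also miss this color.

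Each tree edge therefore receives two colors from its first link and the third color from its second link. So for each color, deleting the links that lack it leaves a 2-edge-connected graph. The three trees give nine deletable sets whose union contains every edge. Intersect them with $P$ and take the most expensive intersection. ∎

We also need a simple way to thin out a family. Let $S$ be a path in $T$, and let $\mathcal F$ be a family of subtrees with nonempty traces on $S$. Let $\mathcal L_1$ be an inclusion-minimal subfamily that covers the same edges of $S$ as $\mathcal F$. Define $\mathcal L_2$ in the same way from $\mathcal F\setminus\mathcal L_1$, and so on. These are the *layers of $\mathcal F$ on $S$*.

**Lemma 3 (layers).** An edge of $S$ that is covered in some layer is covered in every earlier layer. Every vertex of $T$ lies in at most two members of each layer.

*Proof.* The first statement holds by construction. If three members of a layer contain $x$, their traces all contain the vertex of $S$ nearest to $x$. Among three subpaths with a common vertex, one is contained in the union of the other two. This contradicts minimality. ∎

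## 3. The grouping lemma

This section is the core of the proof. It is used only in the analysis.

**Lemma 4 (grouping).** Let $H$ be a set of links covering all edges of a rooted tree $T$, and let $k\ge1$ be an integer. Let $P$ be a set of tree edges with weights $p\ge0$. Suppose that every $t\in P$ is certified by $H$ and satisfies $|H(t)|\le k$. Then $H$ can be partitioned into *groups* such that:

1. each group is $137k^3$-thin, and the union of its paths is a subtree;
2. the edges of $P$ that are certified by some single group have total weight at least $p(P)/1200$.

*Proof.* We may ignore the subtree requirement. Splitting a group into the connected components of the union of its paths preserves both thinness and certification.

For each end of each link, attach a new leaf to that end and extend the link to the leaf. Every link now has two nonempty legs, each ending in a *private* edge covered by no other link. The hypotheses still hold. A partition that works for the enlarged tree also works for the original tree.

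We construct a random partition that has the required weight in expectation.

### Step 1. Bundles and owners

Order the children of each vertex, so that each link has a left leg and a right leg. Two links are *parallel* if their legs have the same two top edges. Order the parallel classes by nondecreasing depth of apex.

For $t\in P$, consider the first class containing a link that covers $t$. The links of this class that cover $t$ either all do so with their left legs, or all do so with their right legs. Let $P_0$ be the set of $t\in P$ for which they use their left legs. After reversing all child orders if necessary, $p(P_0)\ge p(P)/2$.

Put two parallel links in the same **bundle** if their left legs share an edge of $P$. This happens exactly when the two left legs have the same highest edge of $P$. A link whose left leg avoids $P$ forms a bundle by itself. Thus the bundles partition $H$, and each has at most $k$ links. A link outside a bundle $\beta$ is *foreign* to $\beta$.

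Refine the order of the classes to a top-down order of $H$ in which each bundle is consecutive. The **owner** of a tree edge is the first link that covers it. We also say that the owner's bundle owns the edge. Note that:

> **(F)** A foreign link that precedes some link of $\beta$ precedes all of $\beta$, and covers no edge owned by $\beta$.

Let $\lambda$ be a leg of a link $h\in\beta$. By (O), the edges of $\lambda$ owned by $h$ form a nonempty bottom part of $\lambda$. We call it the **segment** of $\lambda$. The segments partition the tree edges.

Likewise, the edges of $\lambda$ owned by $\beta$ form a nonempty bottom part $\lambda^-$. Let $\lambda^+=\lambda\setminus\lambda^-$, which may be empty.

The **patron** of $\beta$ is the owner of the edge just above the common apex of the links of $\beta$. There is no patron if this apex is the root.

### Step 2. Helpers

Fix a leg $\lambda$ of a link $h\in\beta$. We define two sets of helper links, $C(\lambda)$ and $W(\lambda)$.

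Consider the foreign links with nonempty trace on $\lambda^-$. Call such a link *outer* if its trace contains the top edge of $\lambda^-$, and *inner* otherwise.

**Inner links.** The edge just above the apex of an inner link lies in $\lambda^-$. So the patron of that link's bundle belongs to $\beta$. Let $C(\lambda)$ consist of the first $k+1$ layers of the inner links on $\lambda^-$. By Lemma 3, $C(\lambda)$ is $2(k+1)$-thin, and:

> **(I)** If an inner link outside $C(\lambda)$ covers $e\in\lambda^-$, then at least $k+1$ links of $C(\lambda)$ cover $e$.

**Outer links.** Call a link $g$ a *neighbor* of $\beta$ if it is the first foreign link on some edge whose parent edge is owned by $\beta$.

Each link $g$ is a neighbor of at most four bundles. To see this, let the edge $e$ in the definition lie on the leg $\mu$ of $g$.

- If $g$ owns $e$, then $e$ is the top edge of the segment of $\mu$. This determines $\beta$.
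- Otherwise, the links preceding $g$ on $e$ form a nonempty subset of $\beta$. By (O), the sets of links preceding $g$ on the various edges of $\mu$ are nested. This again determines $\beta$.

So each of the two legs of $g$ accounts for at most two bundles.

The trace of an outer link $g$ is a prefix (top part) of $\lambda^-$. Since the relevant leg of $g$ ends in a private edge, it leaves $\lambda$ by an edge $e$ immediately after this prefix. The first foreign link on $e$ is a neighbor of $\beta$. By (O), it has the same trace on $\lambda^-$ as $g$.

For each prefix that is the trace of an outer link, select one neighbor with that trace. Put the neighbors selected for the $k+1$ longest such prefixes into $W(\lambda)$, or all of them if there are fewer. An edge $t\in P\cap\lambda^-$ lies in at most $k$ of these prefixes. Therefore:

> **(N)** Among the traces of outer links, $W(\lambda)$ represents every one that contains $t$, and the longest one that avoids $t$.

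**Escorts.** Suppose $\lambda^+\ne\emptyset$. Let $S$ be the segment containing the lowest edge of $\lambda^+$. Let $z$ be the owner of $S$, and let $s$ be the top edge of $S$.

Call $\lambda$ *sheltered* if $S$ contains the edge just above the apex of $h$. In this case $\lambda^+\subseteq S$, and $z$ is the patron of $\beta$. Otherwise call $\lambda$ *exposed*. In this case $s\in\lambda^+$.

A *feeder* of $S$ is a leg $\mu$ of a link other than $z$ such that $s\in\mu$ and every edge of $\mu$ below $s$ lies in $S$ or in the segment of $\mu$. A leg feeds at most one segment, namely the one containing the edge just above its own segment.

For each bundle that has a feeder of $S$ and does not contain $z$, choose a feeder with the longest trace on $S$. Call its link the *representative* of that bundle at $S$. Form two lists, each consisting of $z$ followed by all the representatives. Sort the first by nonincreasing length of trace on $S$, and the second by the top-down order. These lists are fixed once for each segment.

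If $\lambda$ is exposed, then $\beta$ has a representative at $S$. Indeed, the owner of the top edge of $\lambda^-$ belongs to $\beta$. Its leg through that edge contains $\lambda^+$ and feeds $S$.

The **escorts** of an exposed leg $\lambda$ are the immediate predecessors of this representative in the two lists. Add them to $W(\lambda)$. They have the following property.

> **(E)** The escorts are foreign to $\beta$. Together they cover $\lambda^+$, and neither covers an edge of $\lambda^-$.

The first escort covers $\lambda^+\cap S$, because all traces in its list are prefixes of $S$. The second escort covers $s$ and precedes $h$, so by (O) it covers the rest of $\lambda^+$. Finally, $z$ avoids $\lambda^-$ by (F). Any other escort is a representative, so each edge below $s$ that it covers is owned by $z$ or by itself. This proves (E).

A link appears in the lists of at most four segments: two as owner and two as representative. Hence it is an escort for at most eight bundles.

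**Claimants.** Let $C(\beta)$ and $W(\beta)$ be the unions of the sets $C(\lambda)$ and $W(\lambda)$ over the at most $2k$ legs of $\beta$. Call $\beta$ a *claimant* of every link in $\beta\cup C(\beta)\cup W(\beta)$. By the counts above, each link has at most $1+1+4+8=14$ claimants.

### Step 3. The random partition

Make each bundle *active* independently with probability $1/106$. An active bundle is *successful* if it has no patron or if the bundle of its patron is inactive.

**Crews.** For each successful $\beta$, start a *crew* with the links $\beta\cup C(\beta)$. These sets are disjoint. Indeed, if $g\in C(\beta)$, then $\beta$ contains the patron of the bundle of $g$. This determines $\beta$, and it shows that the bundle of $g$ is not successful.

Next, add each remaining link that lies in $W(\beta)$ for some successful $\beta$ to the crew of one such $\beta$. Links that belong to no crew are *loose*.

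The links of $\beta$ share their apex, and each helper shares an edge with one of them. So the paths of a crew form a subtree. Since $|W(\lambda)|\le k+3$, each vertex lies on at most
$$k+2k\bigl(2(k+1)+(k+3)\bigr)\le17k^2$$
links of any one crew.

**Groups.** For each segment $S$, consider the successful bundles $\beta$ such that the edge just above the apex of $\beta$ lies in $S$ and the crew of $\beta$ covers an edge of $S$. Divide their crews into layers on $S$. Each crew takes part for at most one segment.

Toss an independent fair coin. According to the outcome, divide the layer indices into the blocks
$$[1,2k],\ [2k+1,4k],\ \dots\qquad\text{or}\qquad[1,k],\ [k+1,3k],\ [3k+1,5k],\ \dots$$
For each $S$, merge all crews in the same block. If the owner of $S$ is loose, also merge it with the first block of $S$. The resulting sets, together with the untouched crews and the remaining loose links as singletons, are the groups.

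A link owns two segments. So a merged group consists of at most two blocks and one loose link. By Lemma 3, a vertex lies in at most $4k$ crews of a block. Hence each vertex lies on at most $8k\cdot17k^2+1\le137k^3$ links of any one group.

### Step 4. A good event for each $t\in P_0$

Let $h\in\beta$ be the owner of $t$. Let $\lambda$ and $\rho$ be the left and right legs of $h$, so that $t\in\lambda^-$. Call the following links *needed*, whenever they exist:

- the two neighbors in $W(\lambda)$ that represent the shortest outer trace containing $t$ and the longest outer trace avoiding $t$ (see (N));
- the neighbor in $W(\rho)$ that represents the longest outer trace on $\rho^-$;
- the escorts of $\lambda$ and of $\rho$.

There are at most seven needed links. Consider the event that $\beta$ is active, and that all other claimants of the needed links and of the patron of $\beta$ are inactive. It requires at most $7\cdot13+14=105$ bundles to be inactive. Its probability is therefore at least
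$$\frac1{106}\Bigl(1-\frac1{106}\Bigr)^{105}>\frac1{300}.$$

On this event, $\beta$ is successful and its crew contains all needed links. Moreover, the patron of $\beta$, if there is one, is either loose or in this crew.

If the crew lies in a layer $i>k$, we also require that layers $i-k,\dots,i$ lie in one block. One outcome of the coin ensures this. The resulting *good event* has probability at least $1/600$.

### Step 5. On the good event, $t$ is certified

Let $K$ be the group containing the crew of $\beta$. The link $h$ separates $t$ from every edge outside $\lambda\cup\rho$. It remains to treat the edges $t'\ne t$ of these two legs, and to show that $|K(t)|\ge2$.

**(a) $t'\in\lambda^-$.** Some $g\in H$ separates $t$ from $t'$. If $g\in\beta\cup C(\lambda)$, then $g\in K$.

Suppose $g$ is inner and not in $C(\lambda)$. By (I) and $|H(t)|\le k$, it does not cover $t$. So it covers $t'$, and (I) gives $|K(t')|\ge k+1>|K(t)|$.

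Suppose $g$ is outer. If $g$ covers $t$, then the shortest outer trace containing $t$ also avoids $t'$. If $g$ covers $t'$, then the longest outer trace avoiding $t$ also contains $t'$. Either way, a needed link separates $t$ from $t'$.

**(b) $|K(t)|\ge2$.** Let $t'$ be the private edge of $\lambda$. It differs from $t$ because $|H(t)|\ge2$. By (a), $K(t)\ne K(t')=\{h\}$. Since $h\in K(t)$, the claim follows.

**(c) $t'\in\mu^+$, where $\mu\in\{\lambda,\rho\}$ is sheltered.** Here $t'$ lies in the segment $S$ that contains the edge just above the apex of $h$. So the crew of $\beta$ belongs to some layer $i$ on $S$.

If $i\le k$, the crew is in the first block, and $K$ contains the patron of $\beta$. The patron covers $t'$, and by (F) it does not cover $t$.

If $i>k$, each of the layers $i-k,\dots,i$ contributes a link covering $t'$ to $K$. So $|K(t')|\ge k+1>|K(t)|$.

**(d) $t'\in\lambda^+$, where $\lambda$ is exposed.** By (E), an escort separates $t$ from $t'$.

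**(e) $t'\in\rho$, and some foreign link covers $t$.** Then a foreign link $g\in K$ covers $t$. This follows from (I) if the given link is inner for $\lambda$, and from the choice of needed links if it is outer.

If $g$ also covered $t'$, it would contain both top edges of $h$. It would then be parallel to $h$, with $t$ on its left leg, and so it would belong to $\beta$. Hence $g$ separates $t$ from $t'$.

**(f) $t'\in\rho$, and no foreign link covers $t$.** Now any foreign link covering $t'$ separates $t$ from $t'$. If $t'\in\rho^+$, use (c) when $\rho$ is sheltered, and an escort when $\rho$ is exposed.

If $t'\in\rho^-$, take $g\in H$ separating $t$ from $t'$. If $g\in\beta$, we are done. Otherwise $g$ covers $t'$. If $g$ is inner for $\rho$, then some link of $C(\rho)$ covers $t'$. If $g$ is outer, then the needed neighbor in $W(\rho)$ covers $t'$.

Thus $K$ certifies $t$. The expected certified weight is at least $p(P_0)/600\ge p(P)/1200$, and some outcome attains this bound. ∎

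## 4. Combining groups to cover vertical paths

The next lemma extends the decomposition theorem of [17] from links to subtrees. This lets us keep each group intact.

**Lemma 5.** Let $\mathcal G$ be a family of subtrees covering all edges of a rooted tree. Let $\mathcal U$ be a family of edge-disjoint vertical paths with nonnegative weights, and let $d\ge1$ be an integer. Then $\mathcal G$ can be partitioned into *parts* such that:

1. each vertex lies in fewer than $2^d$ members of any one part;
2. the paths of $\mathcal U$ that are entirely covered by a single part carry at least a fraction $1-1/d$ of the total weight.

*Proof.* For each $u\in\mathcal U$, choose an inclusion-minimal cover of its edges by members of $\mathcal G$. Among such covers, choose one whose highest apex is as deep as possible. List its members as $g_0,g_1,\dots,g_j$ from top to bottom along $u$. Call $g_0$ the *leader* of $u$, and call $g_1,\dots,g_j$ the *children of $g_0$ via $u$*.

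Only $g_0$ contains the top edge of $u$. So the apex of each child is an interior vertex of $u$, strictly below the apex of $g_0$. A member can be a child only via the path that contains the edge just above its apex. Hence the child relation defines a forest on $\mathcal G$.

Let $g^*$ be the union of $g$ and all its descendants in this forest. Each chosen cover has a connected union. By induction, $g^*$ is a subtree with the same apex as $g$.

Fix a vertex $x$, and call $g$ *relevant* if $x\in g^*$. We show that each member $g_0$ has at most two relevant children.

*There are at most two via any one path $u$.* Let $g$ be a child via $u$. Every proper descendant of $g$ lies below the top edge $f$ of some path $u'\ne u$ led by $g$, and $f\in g$. No vertex of $u$ lies below $f$. Otherwise $f$ would lie between the apex of $g$ and that vertex, and so $f$ would belong to $u$. Thus every vertex of $u$ in $g^*$ is in $g$.

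If $g$ is relevant, it therefore contains the vertex of $u$ nearest to $x$. By minimality of the cover, at most two of its members contain that vertex.

*All relevant children come via the same path.* Suppose $g$ and $g'$ are relevant children of $g_0$ via distinct paths $u$ and $u'$. Their apexes are distinct and lie on the path from the root to $x$. Say the apex of $g$ is higher.

The edge just above the apex of $g$ belongs to $u$, and so not to $u'$. Hence the part of $u'$ above the apex of $g'$ lies between the apex of $g$ and $x$. It is therefore covered by $g^*$. The rest of $u'$ is covered by $g'$ and the later children via $u'$.

All these members have apexes strictly below the apex of $g_0$. This contradicts the choice of the cover of $u'$.

Now give each path the depth of its leader in the forest. Choose a residue modulo $d$ whose paths carry at most a fraction $1/d$ of the weight. Delete the forest edges from all members at these depths to their children, and let the parts be the remaining trees.

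Every path outside the chosen residue has its cover inside one part. Each part has at most $d$ levels, so at most $1+2+\dots+2^{d-1}$ of its members contain $x$. ∎

## 5. Optimizing over thin sets

Consider a rooted tree with link costs and a family $\mathcal U$ of edge-disjoint vertical paths. An *item* is a path of $\mathcal U$ or a tree edge, and each item has a nonnegative reward. A link set **collects** the paths that it covers entirely and the tree edges that it certifies.

**Lemma 6.** For fixed $w$, a $w$-thin link set maximizing collected reward minus cost can be found in polynomial time.

*Proof.* Since rewards are nonnegative, we may choose the link set $K$ together with a set of *claimed* items that it must collect.

For a vertex $v$, let $T_v$ be the subtree rooted at $v$ and let $e_v$ be the parent edge of $v$. Put $E_v=E(T_v)\cup\{e_v\}$. At the root, $e_v$ is omitted.

A partial solution at $v$ chooses a set $K$ of links meeting $T_v$, with at most $w$ through each vertex of $T_v$. It also makes claims among the items meeting $E_v$. These claims must be valid inside $E_v$:

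- all edges of a claimed path that lie in $E_v$ are covered;
- a claimed edge $t$ has $|K(t)|\ge2$ and $K(t)\ne K(t')$ for all other $t'\in E_v$.

We count each link's cost at its apex, each path's reward at its top edge, and each edge's reward at that edge.

The *state* of a partial solution records:

- the set $Y=K(e_v)$;
- a bit saying whether $e_v$ lies on a claimed path;
- for each nonempty $Z\subseteq Y$, whether $K(t)=Z$ holds for no edge $t\in E_v$, for a claimed edge, or only for unclaimed edges.

There are polynomially many states for fixed $w$. We compute the best value of each state from the leaves upward.

At $v$, enumerate the set of at most $w$ links through $v$. This determines $Y$ for $v$ and for each child. At most $2w$ children have $Y\ne\emptyset$, and every other child has only one possible state. Enumerate the states of the former children, and the claims on $e_v$ and on its path.

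Regard $\{e_v\}$ and the sets $E_{v'}$, for the children $v'$, as separate pieces. If edges in different pieces have the same nonempty covering set $Z$, then all links of $Z$ pass through $v$. So $Z$ is recorded in the states of the children involved. A combination is therefore valid exactly when the following hold:

- the claims at $e_v$ are locally valid;
- the bits agree along any path continuing through $v$;
- no set $Z$ is claimed in one piece and also occurs in another.

The new state and its value are determined by the enumerated data. ∎

## 6. Tailoring the tree

Lemma 4 needs tree edges that are covered by few links of the unknown optimum. We obtain such edges by buying a cheap edge set and changing the tree. Covering heavily loaded cuts at small cost is an idea from [1, 5].

Fix a spanning tree $T$ of $G$ and let $\tau=c(T)$. Put $p_e=c_e$ for $e\in T$, and $p_e=0$ otherwise.

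Let $T\subseteq B\subseteq E$. Call two vertices equivalent if no cut with at most two edges of $B$ separates them. Contract each equivalence class and discard loops, obtaining a graph $G_B$. Every cut with at most two edges of $B$ survives in $G_B$.

In the image of $B$, no two vertices are joined by three edge-disjoint paths. So its cycles are edge-disjoint. We call this image the *cactus* of $B$. Delete an edge of least $p$-weight from each of its cycles to obtain a spanning tree $T_B$ of $G_B$.

Each edge of $T_B$ is covered by at most one link from $B$. Let $Z_B$ be the set of edges of $T$ that became loops. Every cycle of the cactus has at least two edges, so
$$c(Z_B)+p(T_B)\ge\tau/2.\tag{1}$$

For $e\notin B$, let $\sigma_B(e)$ be the $p$-weight of the path of $e$ in $T_B$, which is zero if $e$ became a loop. For $e\in B$, put $\sigma_B(e)=0$.

**Lemma 7.** For every fixed integer $q\ge1$, we can compute in polynomial time a list of sets $B\supseteq T$, each with $c(B)\le(1+4/q)\tau$, that has the following property. For every $H\subseteq E$, some $B$ in the list satisfies
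$$\sum_{e\in H}\sigma_B(e)\le20q\,\bigl(c(H)+\tau\bigr).$$

We first prove a hitting lemma. A cut with at most two edges of $B$ meets $B$ in one bridge, in two bridges, or in two edges of one cactus cycle. Call it *simple for $B$* in the first and third cases.

**Lemma 8.** Let $M$ be a multiset of edges and let $b\ge1$ be an integer. In time polynomial in $m$, $|M|$ and $b$, we can find $R\subseteq M$ with $c(R)\le2c(M)/b$ that meets every cut that is simple for $B$ and contains at least $6b$ members of $M$.

*Proof.* Double the bridges of the cactus, take an Euler tour, and number the vertices of $G_B$ in order of first visit. The tour crosses a simple cut exactly twice. So the side of the cut that avoids the starting vertex is an interval $[i,j]$.

Write each non-loop edge as $(y,z)$ with $y<z$. An edge in this cut satisfies either $y<i\le z\le j$ or $i\le y\le j<z$. At least $3b$ members of $M$ in the cut are of the same type. By symmetry, it suffices to handle the first type at cost $c(M)/b$. We use a coloring argument of Asinowski et al. [3].

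Insert the members of $M$, in order of increasing $y$, into a list sorted by $z$. Maintain a partial coloring with $b$ colors such that:

- no color repeats among any $b$ or fewer consecutive entries;
- any $3b$ consecutive entries contain all colors.

Insert each new entry uncolored, which preserves the first condition. Suppose that some $3b$ consecutive entries now miss a color. Their middle $b$ entries include at most $b-1$ colored ones. Give the missing color to an uncolored middle entry. This preserves the first condition. Repeat until the second condition holds. No color is ever changed.

Once exactly the edges with $y<i$ have been inserted, those with $z\in[i,j]$ are consecutive in the list. If there are at least $3b$ of them, they contain every color. So the cheapest color class suffices. ∎

*Proof of Lemma 7.* If $\tau=0$, take $B=T$. Otherwise put $\hat c_e=c_e+\tau/m$.

**Handling one fractional vector.** Let $x\ge0$ satisfy $\sum_e\hat c_ex_e=\tau$. Then $x_e\le m$ for all $e$. Let $M$ contain $\lfloor mx_e\rfloor$ copies of each edge $e$, so that $c(M)\le m\tau$. Put $b=qm$.

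Apply Lemma 8 to $T$ and the members of $M$ outside $T$. Add the resulting edges to $T$ to obtain $B_1$. Apply the lemma again to $B_1$ and the members of $M$ outside $B_1$, and add the resulting edges to obtain $B$. Then $c(B)\le(1+4/q)\tau$.

A cut with just one edge of $B_1$ is simple for $T$ and was missed in the first application. So it has fewer than $6b$ members of $M$ outside $T$.

Now let $\delta$ be a cut with at most two edges of $B$. If its $B_1$-edges are bridges of $B_1$, then $\delta$ is contained in the union of at most two cuts of the kind just considered. Otherwise $\delta$ is simple for $B_1$ and was missed in the second application. In both cases $\delta$ has fewer than $12b$ members of $M$ outside $B$. Hence
$$x(\delta\setminus B)\le12q+1.$$

This applies to every fundamental cut of $T_B$. Summing over these cuts with weights $p$ gives
$$\sum_e x_e\,\sigma_B(e)\le(12q+1)\,\tau.\tag{2}$$

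**Handling all edge sets.** We use multiplicative weights [2]. Start with $\omega_e=1$ for all $e$, and run $N=m^2$ rounds. In each round, put $\Omega=\sum_e\omega_e$ and construct $B$ as above for
$$x_e=\frac{\omega_e}{\Omega}\cdot\frac{\tau}{\hat c_e}.$$
Add $B$ to the list. Let $s_e=\sigma_B(e)/\hat c_e\in[0,m]$, and multiply $\omega_e$ by $1+s_e/m$. All numbers have polynomial bit length.

By (2), $\sum_e\omega_es_e\le(12q+1)\Omega$ in each round. So at the end $\Omega\le m\exp\bigl(N(12q+1)/m\bigr)$.

Let $\bar s_e$ be the average of $s_e$ over the rounds. Since $1+y\ge2^y$ on $[0,1]$, at the end $\omega_e\ge2^{N\bar s_e/m}$. Therefore
$$\bar s_e\le\frac{m\log_2m}{N}+\frac{12q+1}{\ln2}\le20q.$$
The average of $\sum_{e\in H}\sigma_B(e)$ over the list is thus at most $20q\,\hat c(H)\le20q\,(c(H)+\tau)$. ∎

## 7. Proof of Theorem 1

Fix the constants
$$\eta=2\cdot10^{-5},\qquad d=2\cdot10^5,\qquad q=2\cdot10^{10},\qquad k=4000q,\qquad w=2^d\cdot137k^3.$$
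Put $\theta=\eta/(1+\eta)$ and $\alpha=1/(9\cdot1200)$.

### The algorithm

**Start.** As in [15], replace each edge by two opposite arcs, each with the cost of the edge. Choose a root $r$, and compute a cheapest pair $A_1,A_2$ of arc-disjoint spanning arborescences rooted at $r$. Name them so that $c(A_1)\le c(A_2)$.

By Edmonds' theorem, the arcs of an optimal solution contain such a pair. Let $T$ be the tree underlying $A_1$, and let $\tau=c(T)$. Then
$$\tau\le\mathrm{OPT},\qquad c(A_2)\le2\,\mathrm{OPT}-\tau.\tag{3}$$

Compute the list of Lemma 7. Perform the following three steps for each $B$ in the list, and return the cheapest result.

**Step 1: an initial augmentation.** Root $T_B$ at the class of $r$. Give each link $e$ of $T_B$ the cost $c'_e=0$ if $e\in B$, and $c'_e=c_e$ otherwise. Let $A$ consist of both orientations of the links from $B$, together with the arcs of $A_2$ whose edges are links outside $B$.

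For every $t\in T_B$, some arc of $A$ enters the subtree below $t$. If $t$ lies on a cactus cycle, use the deleted edge of that cycle. Otherwise $t$ is the only edge of $B$ in its fundamental cut. Then $A_1$ enters the lower side of this cut along $t$, so $A_2$ enters it along an edge outside $B$.

Put $A$ in top-down order, and assign each $t$ to the first arc that enters the subtree below $t$. By the argument for (O), the edges assigned to an arc form a bottom part of the leg that ends at its head.

This partitions the edges of $T_B$ into a family $\mathcal U$ of vertical paths. Each $u\in\mathcal U$ is covered by the link $\ell_u$ of its arc, and
$$\Phi:=\sum_{u\in\mathcal U}c'(\ell_u)\le c(A_2)\le2\,\mathrm{OPT}-\tau.\tag{4}$$

**Step 2: greedy improvement.** Give each path $u\in\mathcal U$ the reward $c'(\ell_u)$, and each edge $t\in T_B$ the reward $p_t/9$.

While some $w$-thin set $K$ collects reward greater than $(1+\eta)c'(K)$, buy $K$ and reset the rewards of the items it collects to zero. Lemma 6 finds such a set whenever one exists. Each iteration resets a positive reward, so there are at most $2|V|$ iterations.

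**Step 3: the refund.** Let $Q\subseteq E$ consist of $B$, the bought links, and the links $\ell_u$ of all uncollected paths. Apply Lemma 2 to $Q$, with $P$ consisting of $Z_B$ and the collected tree edges. Delete the resulting set from $Q$.

All steps are deterministic and take polynomial time.

### Feasibility

Any cut with at most two edges of $Q$ has at most two edges of $B$, and so it is a cut of $G_B$. Every edge of $T_B$ is covered by a link of $Q$. Hence $Q$ is 2-edge-connected.

A cut of $G_B$ contains no edge of $Z_B$. By (C), a cut of $G_B$ that contains a collected tree edge has at least three edges of $Q$. So the hypothesis of Lemma 2 holds, and the output is feasible.

### Cost

Let $X$ be the total original reward of the collected items. The bought links have $c'$-cost at most $X/(1+\eta)$. Each collected path saves its reward, because its link need not be added. Lemma 2 saves at least the rewards of the collected edges plus $c(Z_B)/9$. So the solution obtained from $B$ has cost
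$$\mathrm{ALG}_B\le c(B)+\Phi-\theta X-c(Z_B)/9.\tag{5}$$

Let $H$ be an optimal solution, and let $B$ be the set that Lemma 7 provides for $H$. By (3),
$$\sum_{e\in H}\sigma_B(e)\le40q\,\mathrm{OPT}.\tag{6}$$

Let $H'$ be the set of edges of $H$ that are links of $T_B$. Then
$$c'(H')\le\mathrm{OPT}-c(H\cap T).\tag{7}$$

Every cut of $G_B$ contains at least two edges of $H$. Hence $H'$ covers all edges of $T_B$. Moreover, a cut containing an edge $t\in T_B\setminus H$ has at least three edges of $T_B\cup H'$. By (C), **$H'$ certifies every edge of $T_B\setminus H$.**

Let $P^*$ be the set of edges of $T_B\setminus H$ that are covered by fewer than $k$ links of $H\setminus B$. At most one link from $B$ covers any tree edge. So $|H'(t)|\le k$ for all $t\in P^*$.

By (6), the tree edges covered by at least $k$ links of $H\setminus B$ have $p$-weight at most $40q\,\mathrm{OPT}/k=\mathrm{OPT}/100$. Together with (1), this gives
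$$p(P^*)\ge\tau/2-c(Z_B)-c(H\cap T)-\mathrm{OPT}/100.\tag{8}$$

Apply Lemma 4 to $H'$ and $P^*$. Then apply Lemma 5 to the subtrees of the resulting groups and to $\mathcal U$. This partitions $H'$ into $w$-thin sets $K_1,\dots,K_j$. The items collected by at least one $K_i$ have total original reward at least
$$(1-1/d)\,\Phi+\alpha\,p(P^*).$$

When Step 2 stops, the remaining reward that $K_i$ would collect is at most $(1+\eta)c'(K_i)$. Summing over $i$, and then using (7), (8) and $\alpha\le1+\eta$, we get
$$
\begin{aligned}
X&\ge(1-1/d)\,\Phi+\alpha\,p(P^*)-(1+\eta)\,c'(H')\\
&\ge(1-1/d)\,\Phi+\alpha\Bigl(\frac\tau2-c(Z_B)-\frac{\mathrm{OPT}}{100}\Bigr)-(1+\eta)\,\mathrm{OPT}.
\end{aligned}
$$

Substitute this into (5). Since $\theta\alpha\le1/9$, the terms in $c(Z_B)$ can be dropped:
$$\mathrm{ALG}_B\le\Bigl(1+\frac4q\Bigr)\tau+\Phi-\theta\Bigl[\Bigl(1-\frac1d\Bigr)\Phi+\alpha\Bigl(\frac\tau2-\frac{\mathrm{OPT}}{100}\Bigr)-(1+\eta)\,\mathrm{OPT}\Bigr].$$

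The right side increases with $\Phi$, so by (4) we may replace $\Phi$ by $2\,\mathrm{OPT}-\tau$. The resulting expression increases with $\tau$, so by (3) we may replace $\tau$ by $\mathrm{OPT}$. This yields
$$\mathrm{ALG}_B\le\Bigl(2+\frac4q-\theta\Bigl(0.49\,\alpha-\frac1d-\eta\Bigr)\Bigr)\mathrm{OPT}.$$

Finally, $0.49\alpha-1/d-\eta>2.03\cdot10^{-5}$ and $\theta>1.99\cdot10^{-5}$. Their product exceeds $4\cdot10^{-10}$, while $4/q=2\cdot10^{-10}$. Hence $\mathrm{ALG}_B\le(2-10^{-10})\,\mathrm{OPT}$. ∎

## References

1. D. Adjiashvili. Beating approximation factor two for weighted tree augmentation with bounded costs. *ACM Trans. Algorithms* 15(2), 2019.
2. S. Arora, E. Hazan, S. Kale. The multiplicative weights update method: a meta-algorithm and applications. *Theory of Computing* 8, 2012.
3. A. Asinowski et al. Coloring hypergraphs induced by dynamic point sets and bottomless rectangles. WADS 2013.
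4. M. Bosch-Calvo, M. Garg, F. Grandoni, F. Hommelsheim, A. Jabal Ameli, A. Lindermayr. A 5/4-approximation for two-edge connectivity. STOC 2025.
5. F. Cecchetto, V. Traub, R. Zenklusen. Bridging the gap between tree and connectivity augmentation: unified and stronger approaches. STOC 2021.
6. V. Cohen-Addad, M. Drygala, N. Klein, O. Svensson. A strong linear programming relaxation for weighted tree augmentation. arXiv:2603.29582, 2026.
7. N. Cohen, Z. Nutov. A (1+ln 2)-approximation algorithm for minimum-cost 2-edge-connectivity augmentation of trees with constant radius. *Theoret. Comput. Sci.* 489–490, 2013.
8. M. DeVos, T. Johnson, P. Seymour. Cut coloring and circuit covering. Manuscript, 2003.
9. J. Edmonds. Edge-disjoint branchings. In *Combinatorial Algorithms*, 1973.
10. F. Grandoni, A. Jabal Ameli, V. Traub. Breaching the 2-approximation barrier for the forest augmentation problem. STOC 2022.
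11. A. Haddadan, A. Newman. Efficient constructions of convex combinations for 2-edge-connected subgraphs on fundamental classes. arXiv:1811.09906.
12. F. Hommelsheim, A. Lindermayr, Z. Liu. A better-than-5/4-approximation for two-edge connectivity. arXiv:2509.19655, 2025.
13. J. Iglesias, R. Ravi. Coloring down: 3/2-approximation for special cases of the weighted tree augmentation problem. arXiv:1707.05240, 2017.
14. K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. *Combinatorica* 21, 2001.
15. S. Khuller, U. Vishkin. Biconnectivity approximations and graph carvings. *J. ACM* 41(2), 1994.
16. A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency.* Springer, 2003, Chapters 51 and 53.
17. V. Traub, R. Zenklusen. Better-than-2 approximations for weighted tree augmentation and applications to Steiner tree. *J. ACM* 72(2), 2025.
18. A. Zelikovsky. Better approximation bounds for the network and Euclidean Steiner tree problems. Technical report, University of Virginia, 1996.
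19. *Breaking the factor-two barrier for bounded-cost weighted two-edge-connected spanning subgraph.* arXiv:2612.07810, 2026.
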